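\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\Lin}{\mathrm{Lin}}

\title{Existence and Linear Stability of Icosahedral Quasicrystals in the Lifshitz--Petrich Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lifshitz--Petrich equation is a Swift--Hohenberg equation with two critical wave numbers. We show that for an open set of parameters it has steady quasi-periodic solutions with icosahedral symmetry in dimension three, and with twelvefold symmetry in dimension two. The solutions are analytic and close to finite sums of plane waves. They are linearly stable in the whole space, and their only neutral Bloch modes are phonons and phasons. The proof compares the linearized operator, written in momentum space, with a block operator that contains resonances of all depths.
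\end{abstract}

The subject of this paper is the equation
\begin{equation}\label{LP}
\partial_t u=\lambda u-c(\Delta+1)^2(\Delta+q^2)^2u+\beta u^2-u^3,\qquad x\in\R^d,
\end{equation}
introduced by Lifshitz and Petrich \cite{LP} as a model of quasicrystalline order. Two cases are treated.
\begin{itemize}
\item[(I)] $d=3$ and $q=\tau=(1+\sqrt5)/2$. Let $\I$ consist of the $30$ unit vectors obtained from $(\pm1,0,0)$ and $\frac12(\pm\tau,\pm1,\pm\tau^{-1})$ by cyclic permutations. Put $\K=\I\cup\tau\I$, and let $\G$ be the full icosahedral group.
\item[(D)] $d=2$ and $q=2\cos(\pi/12)$. With $\zeta=e^{i\pi/6}$, put $\K=\{\zeta^j,\ \zeta^j(1+\zeta):0\le j<12\}\subset\mathbb C=\R^2$, and let $\G$ be the dihedral group of order $24$.
\end{itemize}
In both cases $\K$ generates a dense subgroup of $\R^d$ of rank $n=2d$. We assume that for some $A>0$
\begin{equation}\label{window}
\lambda=\kappa A^2-T\beta A,\qquad b_-<\beta/A<b_+,
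\end{equation}
where
\[
(T,\kappa,b_-,b_+)=\left(16,\,513,\,\tfrac{465}{8},\,\tfrac{513}{8}\right)\ \text{in (I)},\qquad
\left(8,\,141,\,\tfrac{141}{8},\,\tfrac{141}{4}\right)\ \text{in (D)}.
\]
Equivalently, $\beta>0$ and $\lambda/\beta^2$ lies in $(-0.12475\ldots,-0.12342\ldots)$ in case (I), and in $(-16/141,0)$ in case (D).

Quasipatterns are best understood in the plane. Their formal expansions contain small denominators \cite{RR}, and suitable truncations solve the equation up to an exponentially small error \cite{IR1}. Exact quasipatterns of the Swift--Hohenberg equation with one critical circle were constructed by Braaksma, Iooss and Stolovitch \cite{BIS} with a Nash--Moser scheme. Extensions to convection and to superposed hexagons are in \cite{BI,IR2}. These constructions exclude a set of values of the bifurcation parameter, and they do not address stability.

In dimension three, the idea that two length scales favour icosahedral order goes back to Mermin and Troian \cite{MT}. Icosahedral states have been found numerically in \eqref{LP} and related models \cite{SAKR,JZS}. Time-dependent solutions that keep a quasicrystalline symmetry are constructed in \cite{MRRZ}. To our knowledge, two problems have remained open for equations of Swift--Hohenberg type: the existence of a steady icosahedral solution, and the linear stability of a quasipattern in any dimension. For \eqref{LP} we solve both.

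\begin{main}
Assume \eqref{window}. There is a locally bounded $c_0=c_0(\lambda,\beta)$ such that the following holds for every $c\ge c_0$.
\begin{enumerate}
\item Equation \eqref{LP} has a real, $\G$-invariant, steady solution
\begin{equation}\label{sol}
u(x)=A\sum_{k\in\K}e^{ik\cdot x}+\tilde u(x),\qquad \|\tilde u\|_{L^\infty(\R^d)}\underset{c\to\infty}{=}O(c^{-1}).
\end{equation}
It is the restriction of an analytic function on an $n$-dimensional torus to a $d$-dimensional plane, and its frequencies lie in the group generated by $\K$. In particular, $u$ has no non-zero period. Shifting the plane gives a family of steady solutions $u_\theta$, $\theta\in\R^n$.

\item For every $\theta$ the linearized operator
\[
\mathcal L_\theta=c(\Delta+1)^2(\Delta+q^2)^2-\lambda-2\beta u_\theta+3u_\theta^2
\]
is non-negative in $L^2(\R^d)$, and zero is not its eigenvalue. Thus every $L^2$ solution of $\partial_t\psi=-\mathcal L_\theta\psi$ decreases to zero in norm.

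\item For every $k\in\R^d$ the operator $\mathcal L_\theta$ is non-negative on the square-summable series of plane waves with momenta in $k+\Z\K$. The only such series that it annihilates are the linear combinations of $\partial u_\theta/\partial\theta_1,\dots,\partial u_\theta/\partial\theta_n$, that is, the $d$ translations and the $d$ phason shifts.
\end{enumerate}
\end{main}

The method comes from the analysis in the space of momenta that Karpeshina and Shterenberg \cite{KS} developed for linear quasi-periodic operators. There the operator becomes a matrix $H(k)$ on a lattice of indices whose momenta are dense. The resonant indices are gathered into blocks, $H(k)$ is expanded about the resulting block operator, and a Diophantine inequality keeps deep resonances far apart. We apply this scheme to the linearization of \eqref{LP}.

The argument runs as follows. In Step I we classify the ways in which a translate of the dense module can meet the two critical spheres. Every resulting block is positive definite, except for copies of the block formed by $\K$ itself. In Step II we build the model operator from these blocks. A copy of $\K$ displaced by a small momentum $p$ has $n$ eigenvalues of order $c|p|^2$. Such copies occur with arbitrarily small $p$, and this is the source of the small denominators. We prove a perturbation formula that is uniform over all these scales. An induction with super-exponentially small corrections then gives the solution, and the same formula gives its stability.

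The main difficulty is that no parameter is available to move the resonances: the frequencies are fixed by symmetry. In \cite{KS} resonances are avoided by cutting holes in an isoenergetic curve. Here Step I shrinks the isoenergetic set to isolated points, and nothing has to be removed. Near these points we use the derivatives of an approximate solution as approximate zero modes. This device is borrowed from Moser's theory of minimal foliations \cite{Mo}. The description of $\K$ by root lattices is classical; see \cite{MP}.

The interval for $\lambda/\beta^2$ in case (I) is narrow, because inequality \eqref{jensen} below is crude. We make no claim about nonlinear stability or about global minimizers of the free energy. The Swift--Hohenberg equation with a single critical sphere is not covered.

\section{Preliminary Remarks}

Put
\[
\sigma(\xi)=(|\xi|^2-1)^2(|\xi|^2-q^2)^2 .
\]
Let $\Gamma=\{m\in\Z^n:\sum m_i\text{ is even}\}$ be the lattice $D_n$, and let $\Phi=\{\pm e_i\pm e_j:i\ne j\}$ be its set of roots. The letters $C$ and $\gamma$ denote large and small positive constants. They depend only on $\beta/A$, and are uniform when $\beta/A$ stays in a compact subset of $(b_-,b_+)$.

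\begin{lemma}\label{lattice}
There is a linear map $\Omega:\R^n\to\R^d$ with $\Omega\Phi=\K$ and
\begin{equation}\label{dioph}
|\Omega m|\ge\gamma/|m|,\qquad m\in\Gamma\setminus\{0\}.
\end{equation}
The action of $\G$ on $\Omega\Gamma$ lifts to an action on $\Gamma$ by isometries. If $m\in\Gamma$ and $\sigma(\Omega m)=0$, then $m\in\Phi$. In case (I), moreover, $y\in\Q^6$ and $\sigma(\Omega y)=0$ imply $|y|^2=2$.
\end{lemma}

\begin{proof}
(I) Take the icosahedron whose vertices are the cyclic permutations of $\frac12(0,\pm1,\pm\tau)$. Let $v_1=\frac12(0,1,\tau)$, let $v_2,\dots,v_6$ be the adjacent vertices, and put $\Omega e_i=v_i$. The differences of adjacent vertices form $\I$ and their sums form $\tau\I$, so $\Omega\Phi=\K$. The group $\G$ acts by signed permutations of the $v_i$. Since $|v_i|^2=\sqrt5\,\tau/4$ and $v_i\cdot v_j=\pm\tau/4$ for $i\ne j$,
\[
4\tau^{-1}|\Omega y|^2\in\sqrt5\,|y|^2+\Q,\qquad y\in\Q^6 .
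\]
Hence $\Omega$ is injective on $\Q^6$. If $|\Omega y|$ is $1$ or $\tau$, the left side is $2\sqrt5\mp2$, and so $|y|^2=2$.

(D) For $z\in\Z[\zeta]$ write $|z|^2=a_1+a_2\sqrt3$ with $a_1,a_2\in\Z$, and put $Q(z)=2(a_1-a_2)$. For $z\ne0$ both numbers $a_1\pm a_2\sqrt3$ are positive. So $Q$ is an even, positive definite, $\G$-invariant form. It equals $2$ whenever $\sigma(z)=0$, in particular on the $24$ vectors of $\K$, which generate $\Z[\zeta]$. The only root lattice of rank $4$ with at least $24$ roots is $D_4$, and it has exactly $24$. Let $\Omega$ be an isometry from $\Gamma$ onto $(\Z[\zeta],Q)$, extended linearly.

In both cases $4|\Omega m|^2$ is a non-zero quadratic integer whose conjugate is $O(|m|^2)$. Its norm is at least $1$ in modulus, which gives \eqref{dioph}.
\end{proof}

Replacing $u$ by $Au$, we may assume
\[
A=1,\qquad \beta=b\in(b_-,b_+),\qquad \lambda=\kappa-Tb,\qquad c=\e^{-2}.
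\]
From now on $\e$ is sufficiently small. We look for solutions
\begin{equation}\label{hull}
u_\theta(x)=\sum_{m\in\Gamma}U(m)e^{i(m\cdot\theta+\Omega m\cdot x)}
\end{equation}
with $U$ real and $\G$-invariant. Such $U$ is even, because $-1\in\G$. Powers of $U$ are understood as convolutions, while $\sigma$ acts pointwise. The steady equation is
\[
F(U):=\e^{-2}\sigma(\Omega\,\cdot)U-\lambda U-bU^2+U^3=0 .
\]
The linearization acts on the coefficients of plane waves with momenta $k+\Omega m$ by the matrix
\[
L(k)=\e^{-2}\sigma(k+\Omega\,\cdot)+W,\qquad W=-\lambda-2bU+3U^2,
\]
where $W$ acts by convolution. With $(S_mf)(l)=f(l-m)$ we have $L(k)S_m=S_mL(k+\Omega m)$. For $h\in\mathbb C^n$, multiplication by $h\cdot l$ is a derivation of the convolution algebra. Therefore the vector-valued sequence $Z(l)=l\,U(l)$ satisfies
\begin{equation}\label{ward}
\bigl(L(0)Z\bigr)(l)=l\,F(U)(l).
\end{equation}

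Let $U_0$ be the indicator of $\Phi$, and let $W_0$, $Z_0$ correspond to $U=U_0$. Fix $\alpha\in\Phi$. As $\alpha'$ runs over $\Phi$, the number $U_0^2(\alpha-\alpha')$ takes the following values:
\[
\begin{array}{l|c|c}
\alpha'&\text{number of such }\alpha'&U_0^2(\alpha-\alpha')\\ \hline
\alpha'=\alpha&1&2n(n-1)\\
\alpha\cdot\alpha'=1&4(n-2)&4(n-2)\\
\alpha\cdot\alpha'=0,\ \text{same support}&2&2(n-1)\\
\text{disjoint supports}&2(n-2)(n-3)&6\\
\alpha\cdot\alpha'=-1&4(n-2)&2\\
\alpha'=-\alpha&1&1
\end{array}
\]
Thus $U_0^2(\alpha)=4(n-2)=T$ and $U_0^3(\alpha)=\kappa$. By the choice of $\lambda$,
\begin{equation}\label{amp}
F(U_0)=0\quad\text{on }\Phi .
\end{equation}

For sequences $f$ and matrices $M$ on $\Gamma$ we use the norms
\begin{gather*}
|f|_\rho=\sum_me^{\rho|m|}|f(m)|,\qquad |f|^*_\rho=\sum_m(1+|m|)^{10}e^{\rho|m|}|f(m)|,\\
\|M\|_\rho=\sum_le^{\rho|l|}\sup_{m-m'=l}|M(m,m')| .
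\end{gather*}
All three are algebra norms. The last one is invariant under taking adjoints, dominates the operator norm in $\ell^2$, and satisfies $|Mf|_\rho\le\|M\|_\rho|f|_\rho$.

\section{Step I. Resonant Blocks}

\subsection{Geometry of the resonant set}

Two points of $\Gamma$ are called \emph{neighbours} if their difference is a root. Put
\[
X(k)=\{m\in\Gamma:\sigma(k+\Omega m)=0\},\qquad \nu=2(n-4).
\]
So $\nu=4$ in case (I) and $\nu=0$ in case (D).

\begin{lemma}\label{geometry}
Let $\sigma(k)=0$, and suppose that $0$ has more than $\nu$ neighbours in $X(k)$. Then one of the following holds:
\begin{itemize}
\item[(a)] $k=\Omega\alpha$ for some $\alpha\in\Phi$, and $X(k)=\Phi-\alpha$;
\item[(b)] $X(k)$ lies in a translate of a set $\Phi'\subset\Phi$ that contains no pair of opposite roots.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lattice}, (a) holds as soon as $k\in\K$.

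(D) Let $\alpha'$ be a neighbour of $0$ in $X(k)$. The conditions $|k|,|k+\Omega\alpha'|\in\{1,q\}$ have at most eight solutions $k$. The eight roots $\alpha$ with $\alpha+\alpha'\in\Phi$ already give eight solutions $\Omega\alpha$. Hence $k\in\K$.

(I) Write $k=r\hat k$ with $r\in\{1,\tau\}$, and put $t(a)=2\hat k\cdot a$ for $a\in\I$. A neighbour corresponds to a vector $sa$, $s\in\{1,\tau\}$, with $r^2+s^2+rs\,t(a)\in\{1,\tau^2\}$. The solutions $(s,t(a))$ are
\[
\begin{array}{ll}
(1,-1),\ (1,\tau^{-1}),\ (\tau,-\tau),\ (\tau,-\tau^{-1})&\text{if }r=1,\\[2pt]
(1,-\tau),\ (1,-\tau^{-1}),\ (\tau,-1),\ (\tau,-\tau)&\text{if }r=\tau .
\end{array}
\]
Call the line $\pm a$ \emph{active} if $|t(a)|\in\{\tau^{-1},1,\tau\}$. An active line gives two neighbours for one of these three values, and one neighbour for each of the others. Since there are at least five neighbours, at least three lines are active. If exactly three are active, two of them have the same $|t|$.

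The set $\I$ is the root system $H_3$. Consider the subgroup of $\G$ generated by the reflections in the active roots. The proper reflection subgroups of $H_3$ have types $A_1$, $A_1^2$, $A_1^3$, $A_2$, $I_2(5)$ \cite{DPR}. The first two have fewer than three root lines. For $A_1^3$ the three values of $t$ satisfy $t_1^2+t_2^2+t_3^2=4$, and for $A_2$ they satisfy $t_1\pm t_2\pm t_3=0$. Either relation forces three active lines to have distinct $|t|$. Two possibilities remain.

\emph{The subgroup is $\G$.} We have $2a\cdot a'\in\Z[\tau]$ for $a,a'\in\I$. Hence the $\Z[\tau]$-span of the active roots is invariant under $\G$, and so it contains $\I$. Thus $t(a)\in\Z[\tau]$ for all $a\in\I$. In particular the coordinates of $2\hat k$ lie in $\Z[\tau]$, and their squares add up to $4$. They and their conjugates are at most $2$ in modulus, so they belong to $\{0,\pm\tau^{-1},\pm1,\pm\tau,\pm2\}$. It follows that either $\hat k\in\I$, or $\hat k=\frac12(1,\tau,\tau^{-1})$ up to signs and a cyclic permutation. In the second case $a=\frac12(\tau,1,\tau^{-1})$ gives $t(a)=1+\tau/2\notin\Z[\tau]$. Therefore $k\in\K$.

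\emph{The subgroup has type $I_2(5)$.} Applying an element of $\G$, we may assume that all active lines are orthogonal to $v_1$. They are then among the lines of
\[
a_0=(1,0,0),\qquad a_{\pm1}=\tfrac12(\tau^{-1},\pm\tau,\mp1),\qquad a_{\pm2}=\tfrac12(-\tau,\pm1,\mp\tau^{-1}).
\]
The numbers $t_j=t(a_j)$, $j\in\Z/5$, satisfy
\[
t_{j-1}+t_{j+1}=\tau^{-1}t_j,\qquad t_{j-2}+t_{j+2}=-\tau t_j .
\]
Any three indices occur together in one of these relations. Up to a common sign, the active solutions $(t_j;\{t_{j-1},t_{j+1}\})$ of the first relation are
\[
(\tau^{-1};\{1,-\tau^{-1}\}),\qquad (1;\{\tau,-1\}),\qquad (\tau;\{\tau,-\tau^{-1}\}).
\]
The active solutions $(t_j;\{t_{j-2},t_{j+2}\})$ of the second are
\[
(-\tau^{-1};\{\tau,-\tau^{-1}\}),\qquad (-1;\{1,\tau^{-1}\}),\qquad (-\tau;\{\tau,1\}).
\]
Up to sign and a symmetry of the pentagon, each of the six occurs in one of the sequences
\[
(t_0,\dots,t_4)=(2,\tau^{-1},-\tau,-\tau,\tau^{-1}),\quad (0,\tau,1,-1,-\tau),\quad (0,-1,-\tau^{-1},\tau^{-1},1).
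\]
These are the sequences of the three coordinate vectors, which belong to $\I$. The symmetries just used are realized by $\G$. Hence $\hat k$ has the same projection onto $v_1^\perp$ as some vector of $\I$. So either $k\in\K$, or $k\notin\K$ is the mirror image in $v_1^\perp$ of some $\Omega\alpha$, $\alpha\in\Phi$.

Consider the second case. The roots mapped into $v_1^\perp$ are $\alpha'=e_i-e_j$ with $i,j\ge2$, and $\alpha$ is not one of them. The neighbours of $0$ are those $\alpha'$ of this form for which $\alpha+\alpha'\in\Phi$. If $\alpha=\pm e_1\pm e_j$, there are only four. So, changing the sign of $k$ if necessary, $\alpha=e_i+e_j$ with $2\le i<j$.

Let $\mathbf 1=e_2+\dots+e_6$. The component of each of $v_2,\dots,v_6$ along $v_1$ is $\Omega\mathbf 1/5$. Therefore $k=\Omega y$ with $y=\alpha-\frac45\mathbf 1$. For $m\in X(k)$ write $y+m=z+\frac15\mathbf 1$, $z\in\Z^6$. Lemma \ref{lattice} gives $|y+m|^2=2$, that is,
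\[
5|z|^2+2\,z\cdot\mathbf 1=9 .
\]
Here $|z|^2$ must be odd, and $|z\cdot\mathbf 1|\le|z|^2$. Hence $|z|^2=3$ and $z\cdot\mathbf 1=-3$. This means that $y+m+\frac45\mathbf 1$ lies in $\Phi'=\{e_i+e_j:2\le i<j\le6\}$, and (b) holds.
\end{proof}

\subsection{Positivity of the blocks}

For $X\subset\Gamma$ let $P_X$ be the projection onto $\ell^2(X)$, and put $H_X=P_XW_0P_X$. Let $\Lin=\{h\cdot Z_0:h\in\mathbb C^n\}$ be the space of linear functions on $\Phi$.

\begin{lemma}\label{blocks}
\begin{itemize}
\item[(i)] If every point of $X$ has at most $\nu$ neighbours in $X$, then $H_X\ge8(b-b_-)$.
\item[(ii)] $H_\Phi\ge0$, and its kernel is $\Lin$.
\item[(iii)] If $X$ lies in a translate of a set $\Phi'$ as in Lemma \ref{geometry}(b), then $H_X\ge\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N_X=P_XU_0P_X$ be the adjacency matrix of $X$. Since $P_XU_0^2P_X\ge N_X^2$,
\begin{equation}\label{jensen}
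H_X\ge g(N_X),\qquad g(x)=Tb-\kappa-2bx+3x^2 .
\end{equation}
The function $g$ decreases on $(-\infty,\nu]$. In case (I) $g(4)=8b-465$, and in case (D) $g(0)=8b-141$. So $g(\nu)=8(b-b_-)$. Under the hypothesis of (i), $\|N_X\|\le\nu$, and (i) follows.

By \eqref{ward} and \eqref{amp}, $H_\Phi$ vanishes on $\Lin$. The constant vector is an eigenvector with eigenvalue
\[
-\lambda-2bT+3\kappa=2\kappa-Tb=T(b_+-b)>0 .
\]
Any function on $\Phi$ can be written uniquely as
\[
f(s_ie_i+s_je_j)=f^0_{ij}+s_if^1_{ij}+s_jf^1_{ji}+s_is_jf^2_{ij},\qquad s_i,s_j=\pm1,
\]
with $f^0,f^2$ symmetric. The matrix $N_\Phi$ acts by
\[
f^0_{ij}\mapsto2\sum_{l\ne i,j}(f^0_{il}+f^0_{jl}),\qquad f^1_{ij}\mapsto2\sum_{l\ne i,j}f^1_{il},\qquad f^2\mapsto0 .
\]
The first map is twice the adjacency matrix of the triangular graph. Its eigenvalues are $4(n-2)$ on the constants, and $2(n-4)$, $-4$ on their complement. The second map has eigenvalue $2(n-2)$ on $\Lin$ and $-2$ on its complement. Thus $N_\Phi\le\nu$ on the orthogonal complement of the constants and $\Lin$. Now \eqref{jensen} gives (ii).

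In (iii), $H_X$ is a principal submatrix of $H_\Phi$. A function in $\Lin$ is odd, so it cannot be supported in $\Phi'$ unless it is zero. There are finitely many such submatrices.
\end{proof}

\begin{lemma}\label{own}
There is $r_0>0$ with the following property. Let $|p|\le r_0$, $t\ge|p|$, $t>0$, and let $f=h\cdot Z_0+w\in\ell^2(\Phi)$ with $w\perp\Lin$. Then the ratio of
\[
t^{-2}\sum_{\alpha\in\Phi}\sigma(p+\Omega\alpha)|f(\alpha)|^2+\langle H_\Phi f,f\rangle
\qquad\text{to}\qquad t^{-2}|p|^2|h|^2+\|w\|^2
\]
lies between $\gamma$ and $C$, unless both vanish.
\end{lemma}

\begin{proof}
We have $\sigma(p+\Omega\alpha)=c_\alpha(\xi\cdot\alpha)^2+O(|p|^3)$, where $c_\alpha>0$ and $\xi=\Omega^{T}p$ satisfies $|\xi|\ge\gamma|p|$. For real $h$,
\[
\sum_{\alpha\in\Phi}(\xi\cdot\alpha)^2(h\cdot\alpha)^2
=4\Bigl(|\xi|^2|h|^2+2(\xi\cdot h)^2+(n-4)\sum_i\xi_i^2h_i^2\Bigr)\ge4|\xi|^2|h|^2 .
\]
Hence $\sum_\alpha\sigma(p+\Omega\alpha)|h\cdot\alpha|^2$ is comparable with $|p|^2|h|^2$ for small $p$ and all complex $h$. By Lemma \ref{blocks}(ii), $\langle H_\Phi f,f\rangle$ is comparable with $\|w\|^2$. Since $t^{-2}\sigma(p+\Omega\alpha)\le C$, the triangle inequality finishes the proof.
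\end{proof}

\section{Step II. The Model Operator}

All estimates of this section are uniform in $k\in\R^d$. We write $p_m=k+\Omega m$.

\subsection{Operator $\hat L(k)$}

Fix $\delta>0$ with the following property. If $\sigma(\xi)\le\delta^2$, there is $\xi'$ with $|\xi-\xi'|\le r_0$ such that
\begin{equation}\label{compact}
l\in\Gamma,\quad|l|\le10,\quad\sigma(\xi+\Omega l)\le\delta^2\qquad\Longrightarrow\qquad l\in X(\xi').
\end{equation}
Such a $\delta$ exists. Otherwise take counterexamples $\xi_j$ with $\delta_j\to0$. Along a subsequence the finite set of $l$ on the left is constant and $\xi_j$ converges. The limit can then serve as $\xi'$ for large $j$, a contradiction.

Let $\mathcal R=\{m:\sigma(p_m)\le\delta^2\}$ be the resonant set, and put $P=P_{\mathcal R}$. The model operator is
\[
\hat L(k)=\e^{-2}\sigma(k+\Omega\,\cdot)+PW_0P .
\]
Let $\mathcal A=\{m:|p_m|\le\e\}$. The sets $m+\Phi$ with $m\in\mathcal A$ are called \emph{acoustic blocks}. They lie in $\mathcal R$, and by \eqref{dioph} they are disjoint. Let $\Pi$ be the orthogonal projection onto $\bigoplus_{m\in\mathcal A}S_m\Lin$.

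The depths of the resonances are recorded in an operator $\Theta\ge0$, defined as multiplication by
\begin{itemize}
\item $|p_m|/\e$ on $S_m\Lin$, for $m\in\mathcal A$;
\item $1$ on the orthogonal complement of $S_m\Lin$ in $\ell^2(m+\Phi)$;
\item $(1+\e^{-2}\sigma(p_l))^{1/2}$ at every site $l$ outside the acoustic blocks.
\end{itemize}
Its kernel is $S_m\Lin$ if $p_m=0$ for some $m$, and is trivial otherwise. We set $\Theta^{-1}=0$ on the kernel.

\begin{lemma}\label{model}
We have $\hat L(k)=\Theta B\Theta$, where $\gamma\le B\le C$ and $B=I$ on $\ker\Theta$. There is $\rho_0\in(0,1]$, independent of $k$ and $\e$, such that $\|B^{-1}\|_{\rho_0}\le C$. Each acoustic block reduces $\hat L(k)$.
\end{lemma}

\begin{proof}
Suppose that $m_0\in\mathcal R$ has more than $\nu$ neighbours in $\mathcal R$. Let $X$ be the set of points of $\mathcal R$ within distance $10$ of $m_0$. Apply \eqref{compact} with $\xi=p_{m_0}$, and then Lemma \ref{geometry} to $\xi'$. We find that either
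\begin{itemize}
\item[(a)] $X\subset m+\Phi$ for some $m$ with $|p_m|\le r_0$, or
\item[(b)] $X$ lies in a translate of a set $\Phi'$.
\end{itemize}
In both cases $X$ has diameter less than $3$, so its distance from $\mathcal R\setminus X$ exceeds $7$. The range of $W_0$ is less than $3$. Hence $\hat L(k)$ is a direct sum over these sets $X$, the remaining part of $\mathcal R$, and the non-resonant sites. Every point of an acoustic block has at least $T>\nu$ neighbours, so each acoustic block is one of the sets $X$.

On an acoustic block, Lemma \ref{own} with $t=\e$ gives
\begin{equation}\label{twosided}
\gamma\Theta^2\le\hat L(k)\le C\Theta^2 .
\end{equation}
On all other summands $\hat L(k)\ge\gamma$, for the following reasons.
\begin{itemize}
\item For a set of type (a) with $|p_m|>\e$, use $\e^{-2}\ge|p_m|^{-2}$ and Lemma \ref{own} with $t=|p_m|$.
\item For a set of type (b), use Lemma \ref{blocks}(iii).
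\item For the remaining part of $\mathcal R$, use Lemma \ref{blocks}(i).
\item At a non-resonant site $\hat L(k)\ge\delta^2/\e^2$.
\end{itemize}
Since $PW_0P$ is bounded, \eqref{twosided} holds on these summands too.

Define $B=\Theta^{-1}\hat L(k)\Theta^{-1}$ on $(\ker\Theta)^\perp$ and $B=I$ on $\ker\Theta$. Then $\gamma\le B\le C$, and $B$ has range less than $3$. In the series $B^{-1}=C^{-1}\sum_j(I-B/C)^j$, the $j$-th power has range at most $3j$ and norm at most $(1-\gamma/C)^j$. So the entries of $B^{-1}$ decay exponentially, at a uniform rate.
\end{proof}

\subsection{Perturbation formula}

Let $U$ be real and even, and suppose that
\begin{equation}\label{near}
|U-U_0|^*_\rho\le\e^{3/2},\qquad |F(U)|^*_\rho<\infty,\qquad 0<\rho\le\rho_0 .
\end{equation}
Write $\Pi f=\sum_{m\in\mathcal A}S_m(h_m\cdot Z_0)$, and define
\[
Yf=(I-\Pi)f+\sum_{m\in\mathcal A}S_m(h_m\cdot Z).
\]
Thus $Y$ replaces the zero modes of each acoustic block by shifted derivatives of $U$. By \eqref{near}, $\|Y-I\|_\rho\le C\e^{3/2}$.

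\begin{theorem}\label{pert}
Under \eqref{near},
\begin{equation}\label{formula}
Y^*L(k)Y=\Theta(B+E)\Theta+G,\qquad \|E\|_\rho\le C\e^{1/2},\qquad \|G\|_\rho\le C|F(U)|^*_\rho .
\end{equation}
Both $E$ and $E^*$ vanish on $\ker\Theta$.
\end{theorem}

\begin{proof}
Put $\Pi^\perp=I-\Pi$. We split $Y^*L(k)Y-\hat L(k)$ by means of $\Pi$ and $\Pi^\perp$. Note that $Y\Pi^\perp=\Pi^\perp$ and $\|\Theta^{-1}\Pi^\perp\|_\rho\le C$.

\emph{The part $\Pi^\perp\cdots\Pi^\perp$} equals $\Pi^\perp(W-PW_0P)\Pi^\perp$. We have $|W-W_0|_\rho\le C\e^{3/2}$. Every non-zero entry of $W_0-PW_0P$ involves a non-resonant site, and at such a site $\Theta^{-1}\le\e/\delta$. The contribution to $E$ is therefore $O(\e)$.

\emph{The part $\Pi^\perp\cdots\Pi$.} Let $m\in\mathcal A$ and $p=p_m$. By \eqref{ward}, and since $\sigma(\Omega\,\cdot)Z_0=0$,
\begin{equation}\label{LZ}
L(k)S_mZ=S_m\bigl(\e^{-2}\sigma(p+\Omega\,\cdot)Z_0+V_p+Z_F\bigr),
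\end{equation}
where $Z_F(l)=l\,F(U)(l)$ and
\[
V_p(l)=\e^{-2}\bigl(\sigma(p+\Omega l)-\sigma(\Omega l)\bigr)(Z-Z_0)(l).
\]
The first term in \eqref{LZ} is $\hat L(k)S_mZ_0$, because $H_\Phi Z_0=0$. The term $Z_F$ is assigned to $G$. As $\sigma$ is a polynomial of degree $8$,
\begin{equation}\label{Vp}
|V_p(l)|\le C\e^{-2}|p|\,(1+|l|)^8|(U-U_0)(l)| .
\end{equation}
After division by $|p|/\e$ this contributes $O(\e^{1/2})$ to $E$. The part $\Pi\cdots\Pi^\perp$ is the adjoint of this one.

\emph{The part $\Pi\cdots\Pi$} consists of the $n\times n$ matrices
\[
\langle L(k)S_mZ_j,\,S_{m'}Z_i\rangle-\langle\hat L(k)S_mZ_{0,j},\,S_{m'}Z_{0,i}\rangle,\qquad m,m'\in\mathcal A .
\]
By symmetry it is enough to treat $|p_m|\le|p_{m'}|$. We insert \eqref{LZ} and again assign the term with $Z_F$ to $G$.

If $m=m'$, what remains is
\[
\e^{-2}\sum_l\bigl(\sigma(p+\Omega l)-\sigma(\Omega l)\bigr)\,l_il_j\bigl(U(l)^2-U_0(l)^2\bigr),
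\]
with ordinary squares of numbers. The factor after the first bracket is even in $l$. So the first bracket can be replaced by
\[
\tfrac12\bigl(\sigma(\Omega l+p)+\sigma(\Omega l-p)\bigr)-\sigma(\Omega l)=O\bigl(|p|^2(1+|l|)^6\bigr).
\]
The sum is then at most $C\e^{3/2}(|p|/\e)^2$.

If $m\ne m'$, the two blocks are disjoint, and what remains is
\[
\bigl\langle S_m\,\e^{-2}\sigma(p_m+\Omega\,\cdot)Z_{0,j},\ S_{m'}(Z-Z_0)_i\bigr\rangle+\bigl\langle S_mV_{p_m,j},\ S_{m'}Z_i\bigr\rangle .
\]
On $\Phi$ we have $\e^{-2}\sigma(p_m+\Omega\,\cdot)\le C|p_m|/\e$. Together with \eqref{near} and \eqref{Vp}, this bounds the expression by $\e^{-1/2}|p_m|\,a(m-m')$. Here $a$ is an even sequence, independent of $m$, with $\sum_l(1+|l|)e^{\rho|l|}a(l)\le C$. Deep resonances are far apart: by \eqref{dioph},
\[
2|p_{m'}|\ge|\Omega(m-m')|\ge\gamma/|m-m'| .
\]
Hence the expression is at most
\[
C\e^{3/2}\,\frac{|p_m|}{\e}\,\frac{|p_{m'}|}{\e}\,|m-m'|\,a(m-m').
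\]
So this part contributes $O(\e^{3/2})$ to $E$.

If $p_m=0$, all the remainders involving $S_m\Lin$ that were not assigned to $G$ are zero. This gives the last assertion.
\end{proof}

\section{Induction}

Here $k=0$, so $\ker\Theta=\Lin$. The matrices below have exponentially decaying entries up to polynomially growing diagonal factors, and they act on exponentially decaying vectors. All series therefore converge absolutely.

\begin{lemma}\label{step}
Let $U$ be real and $\G$-invariant and satisfy \eqref{near}. Put $\eta=|F(U)|^*_\rho$, and let $0<s<\rho$. There is a real $\G$-invariant $\psi$ with
\[
|\psi|^*_{\rho-s}\le Cs^{-12}\eta,\qquad |F(U)+L(0)\psi|^*_{\rho-s}\le Cs^{-12}\eta^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{model} and Theorem \ref{pert}, the perturbation series for $(B+E)^{-1}$ converges and $\|(B+E)^{-1}\|_\rho\le C$. This inverse preserves $\Lin^\perp$. Since $F(U)$ is even and $Z$ is odd, $Y^*F(U)\perp\Lin$. Put
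\[
\chi=\Theta^{-1}(B+E)^{-1}\Theta^{-1}Y^*F(U),\qquad \psi=-Y\chi .
\]
Then $\Theta(B+E)\Theta\chi=Y^*F(U)$, and \eqref{formula} gives
\[
F(U)+L(0)\psi=-(Y^*)^{-1}G\chi .
\]
By \eqref{dioph}, $\Theta^{-1}$ has norm at most $C(1+|m|)$ on the acoustic block $m+\Phi$. Elsewhere it is diagonal and at most $1$. Hence
\[
|\Theta^{-1}f|_{\rho'-s/3}\le Cs^{-1}|f|_{\rho'},\qquad\text{and so}\qquad |\chi|_{\rho-2s/3}\le Cs^{-2}\eta .
\]
Both estimates now follow from $|f|^*_{\rho'-s/3}\le Cs^{-10}|f|_{\rho'}$. Finally, take the real part of $\psi$ and average it over $\G$. The estimates survive, because $L(0)$, $F(U)$ and the norms are invariant.
\end{proof}

\begin{proof}[Proof of statement 1]
The sequence $F(U_0)$ is finitely supported and independent of $\e$, and by \eqref{amp} it vanishes on $\Phi$. Off $\Phi$ we have $\sigma(\Omega m)\ne0$ by Lemma \ref{lattice}. Put
\[
U^{(0)}=U_0\ \text{ on }\Phi,\qquad U^{(0)}(m)=-\e^2\,\frac{F(U_0)(m)}{\sigma(\Omega m)}\ \text{ off }\Phi .
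\]
Then $|U^{(0)}-U_0|^*_{\rho_0}\le C\e^2$ and $|F(U^{(0)})|^*_{\rho_0}\le C\e^2$.

Let $\rho_j=\frac12\rho_0(1+2^{-j})$ and $\eta_j=|F(U^{(j)})|^*_{\rho_j}$. Given $U^{(j)}$, take $\psi_j$ from Lemma \ref{step} with $s=\rho_j-\rho_{j+1}$, and put $U^{(j+1)}=U^{(j)}+\psi_j$. We have
\[
F(U+\psi)=F(U)+L(0)\psi+(3U-b)\psi^2+\psi^3 .
\]
So, as long as \eqref{near} holds and $|\psi_j|^*_{\rho_{j+1}}\le1$,
\[
\eta_{j+1}\le C_12^{24j}\eta_j^2,\qquad C_1\ge1 .
\]
The numbers $\mu_j=C_12^{24(j+1)}\eta_j$ satisfy $\mu_{j+1}\le\mu_j^2$ and $\mu_0\le C\e^2$. Also $|\psi_j|^*_{\rho_{j+1}}\le C\mu_j$. Hence $\mu_j\le(C\e^2)^{2^j}$ and $|U^{(j)}-U_0|^*_{\rho_j}\le C\e^2\le\e^{3/2}$, and the induction continues indefinitely.

The limit $U$ is real and $\G$-invariant, and
\begin{equation}\label{limit}
F(U)=0,\qquad |U-U_0|^*_{\rho_0/2}\le C\e^2 .
\end{equation}
Formula \eqref{hull} gives the solutions $u_\theta$ and \eqref{sol}. All coefficients $U(\alpha)$, $\alpha\in\Phi$, are non-zero. A period $y$ would therefore satisfy $k\cdot y\in2\pi\Z$ for all $k$ in the dense group $\Omega\Gamma$, and so $y=0$.
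\end{proof}

\section{Spectrum of the Linearized Operator}

Let $U$ be the solution \eqref{limit}. Then $G=0$ in \eqref{formula}, for every $k$.

\begin{proof}[Proof of statement 3]
Let $\tilde\Theta$ equal $\Theta$ on the acoustic blocks and $I$ elsewhere. It is bounded, $\tilde\Theta^2\le\Theta^2$, and it has the same kernel as $\Theta$. For finitely supported $f$, Lemma \ref{model} and Theorem \ref{pert} give
\begin{equation}\label{coercive}
\langle L(k)f,f\rangle=\langle(B+E)\Theta Y^{-1}f,\Theta Y^{-1}f\rangle\ge\gamma\|\tilde\Theta Y^{-1}f\|^2 .
\end{equation}
Such $f$ form a core, so the inequality between the outer terms holds on the domain of $L(k)$. Thus $L(k)\ge0$ and $\ker L(k)\subset Y\ker\Theta$. The last space is trivial unless $k=-\Omega m$ for some $m\in\Gamma$. In that case it consists of the vectors $S_m(h\cdot Z)$. By \eqref{ward} they belong to $\ker L(k)$, and the corresponding series of plane waves are $-i\,h\cdot\partial_\theta u_\theta$.
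\end{proof}

\begin{proof}[Proof of statement 2]
Consider families of matrices of the form
\[
M(k)(m,m')=a_{m-m'}(k+\Omega m),
\]
with measurable $a_l$ and $\sum_l\sup|a_l|<\infty$. They form a $*$-algebra, which contains $W$, $\tilde\Theta$, $Y$ and $Y^{-1}$. The formula
\[
(M_\theta g)(\xi)=\sum_le^{il\cdot\theta}a_l(\xi)\,g(\xi-\Omega l)
\]
defines a $*$-representation of this algebra in $L^2(\R^d)$. Applied to $L(k)$, the same formula gives the Fourier transform of $\mathcal L_\theta$.

Let $g\in C_0^\infty(\R^d)$, let $\Lambda$ be the intersection of $\Gamma$ with a large ball, and put
\[
f_k(m)=1_\Lambda(m)\,e^{-im\cdot\theta}g(k+\Omega m).
\]
Since $|\Lambda\cap(\Lambda+l)|/|\Lambda|\to1$ for each $l$ as the ball grows,
\[
\langle M_\theta g,g\rangle=\lim_\Lambda\frac1{|\Lambda|}\int_{\R^d}\langle M(k)f_k,f_k\rangle\,dk .
\]
The same identity holds for the unbounded diagonal part of $L(k)$. Hence \eqref{coercive} yields
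\[
\langle\mathcal L_\theta\psi,\psi\rangle\ge\gamma\|\tilde\Theta_\theta Y_\theta^{-1}\hat\psi\|^2,
\]
first for $\hat\psi\in C_0^\infty$, and then by continuity on the domain $H^8(\R^d)$.

It remains to see that $\tilde\Theta_\theta$ is injective. It is the identity outside the disjoint balls of radius $\e$ centred at the points of $\K$. For $|p|\le\e$ it acts on the vector $(g(p+\Omega\alpha))_{\alpha\in\Phi}$ by a Hermitian matrix with eigenvalues $1$ and $|p|/\e$. These are non-zero for almost every $p$. So $\mathcal L_\theta\ge0$ and $\ker\mathcal L_\theta=\{0\}$. By the spectral theorem, $\|e^{-t\mathcal L_\theta}\psi\|$ decreases to zero for every $\psi\in L^2(\R^d)$.
\end{proof}

\end{document}
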